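\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks[1]
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\out}{\mathrm{out}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}

\title[Rotational flows past slender cones]{Rotational supersonic flows past slender cones and a sharp threshold for Ferri's singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct conical solutions with an attached shock to the three-dimensional steady full Euler system, for a uniform supersonic flow past a class of slender cones without axial symmetry. The Mach number and the adiabatic exponent are arbitrary, and the cross section need not be close to a disc. The flows are rotational, and their entropy is many-valued on finitely many generators of the cone, as predicted by Ferri. The construction requires the cross flow of slender body theory to approach these generators at a rate less than $1/2$. This number is sharp: we prove that a node of that cross flow which attracts at a larger rate cannot persist in the Euler system, however slender the cone is. In particular, the slender body cross flow approximates an Euler flow with uniformly small relative error for elliptic cones of axis ratio less than $\sqrt2$, and does not when the ratio exceeds $\sqrt2$. For yawed circular cones the transition occurs when the angle of attack is one quarter of the half-angle.
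\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a uniform supersonic stream past an infinite cone which is not a body of revolution about the direction of the stream. The gas obeys the steady Euler system
\begin{equation}\label{euler}
\begin{cases}
\dv(\rho\mathbf u)=0,\\
\dv(\rho\mathbf u\otimes\mathbf u)+\nabla p=0,\\
\dv(\rho B\mathbf u)=0.
\end{cases}
\end{equation}
Here $p=\gamma^{-1}e^{\gamma S}\rho^\gamma$ with $\gamma>1$, and $S$ is the entropy. The enthalpy, the sound speed and the Bernoulli function are given by
\[
h=\frac{\gamma p}{(\gamma-1)\rho},\qquad c^2=(\gamma-1)h,\qquad B=\frac12|\mathbf u|^2+h,
\]
so that $dh=h\,dS+dp/\rho$. The incoming state is $\rho=c=1$, $S=0$, $\mathbf u=M\mathbf e_3$ with $M>1$.

Let $(r,\theta,\varphi)$ be spherical coordinates about $\mathbf e_3$. A flow is conical if it does not depend on $r$. Write $\mathbf u=f\mathbf e_r+v$, where the \emph{cross flow} $v$ is tangent to the unit sphere, and put $q=|v|$. Then $B$ is constant, and \eqref{euler} becomes the following system on the sphere:
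\begin{equation}\label{con}
\begin{cases}
\dv(\rho v)+2\rho f=0,\\
v\cdot\nabla f=q^2,\\
\nabla_vv+fv+\rho^{-1}\nabla p=0,\\
v\cdot\nabla S=0,\qquad h=B-\frac12(f^2+q^2).
\end{cases}
\end{equation}

The solutions depending only on $\theta$ go back to Busemann and to Taylor and Maccoll; see \cite{cf48,tm33}, and \cite{lqsy} for the hypersonic limit. Flows past perturbed cones were studied in \cite{ch01,cl05,cxy02,lwy14,ll99}, among many other works. These papers assume potential flow or axial symmetry, or else perturb the flow past a circular cone. Weng and Yuan \cite{wy} analyzed the solutions depending on $\theta$ with swirl. They also constructed smooth rotational solutions of \eqref{con} depending on both angles, in a zone $\theta_-<\theta<\theta_+$ which the gas enters on one side and leaves on the other. Their argument uses that the polar velocity never vanishes. For a yawed cone, Qu, Su and Yuan \cite{qsy} studied measure solutions with an infinitely thin shock layer.

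On a solid cone the cross flow has stagnation points, and this changes the problem. A shock which is not axisymmetric gives different entropies to different streamlines, and these streamlines run into the same stagnation point. Ferri \cite{fe51} pointed out this \emph{vortical singularity} when he examined Stone's expansion \cite{st48} for a slightly yawed cone. He also suggested that it leaves the body at large incidence. Its local structure and the adjacent entropy layer were studied formally by Melnik \cite{me67}, Smith \cite{sm72} and others; see \cite{ba91,bu85}. For unsteady self-similar flows in the plane, a related singularity was found by Serre \cite{se07}, and the resulting loss of regularity was proved by Chen, Feldman and Xiang \cite{cfx}. We know of no published construction of a solution to \eqref{con} past a given cone which contains Ferri's singularity.

We construct such solutions for cones of small thickness $\tau$ whose stagnation points lie in planes of symmetry. Slender body theory \cite{wa49} predicts an explicit planar potential cross flow near the body. A particle approaches a sink of this cross flow on the body like $r^{-a}$, where $a$ depends only on the cross section. Theorem \ref{exist} shows that if $a<1/2$, then there is an Euler flow with this cross flow as its leading term, up to the stagnation points. It also justifies Lighthill's formula \cite{li48} for the position of the shock, in which only the area of the cross section appears.

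The entropy jump is of order $\tau^{12}$, so one might expect the same conclusion for every $a$. Theorem \ref{non} shows that this is false. In conical variables the circulation created by the shock decays like $r^{-1}$, while a loop of diameter $r^{-a}$ at a node carries a circulation of order at most $r^{-2a}$. This excludes the nodes of slender body theory, on the body or lifted off, whose two rates both exceed $1/2$.

The main difficulty in the existence proof is that the vorticity is in general unbounded along the body, and the velocity has no useful regularity across the streamlines there. We multiply the cross flow by a scalar factor which is built from integrals of $dS$ across the entropy layer. The new field has the same streamlines, and its divergence and curl can be estimated in a Morrey norm. The estimate comes from conservation of mass, and it closes when $a<1/2$. The shock lies within $O(\tau^4)$ of the Mach cone, where ellipticity degenerates. There we use Lighthill's profile, an explicit barrier, and parabolically scaled norms of the kind used by Chen and Feldman \cite{cf10}.

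Section \ref{s2} formulates the problem and states the theorems. Section \ref{s3} proves the nonexistence theorem. Section \ref{s4} treats the weak shock, and Section \ref{s5} completes the construction.

\section{The conical flows past a slender cone and the main theorems}\label{s2}

\subsection{The slender body cross flow and the free boundary problem}

Vector fields on the sphere will be identified with $1$-forms. The incoming flow has $f=F_\infty:=M\cos\theta$ and $v=v_\infty:=dF_\infty$. Put $\beta=\sqrt{M^2-1}$ and $\theta_\mu=\arcsin(1/M)$. Near the axis we use the coordinate
\[
\xi=\frac2\tau\tan\frac\theta2\,(\cos\varphi,\sin\varphi),
\]
in which the metric is $\tau^2\Lambda|d\xi|^2$, with $\Lambda=(1+\tau^2|\xi|^2/4)^{-2}$. The scaled cross flow is the planar field $V$ defined by $v=M\tau^2V\cdot d\xi$. Thus $q^2=M^2\tau^2|V|^2/\Lambda$, and the streamlines of $v$ satisfy $d\xi/dt=MV/\Lambda$.

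The body is the cone over $\{\xi\in D_\tau\}$. Here $D_\tau$ are smooth, bounded, simply connected domains which converge in $C^\infty$ to such a domain $D$ as $\tau\to0$. The incidence is described by the position of $D$ relative to the origin. Put $m=|D|/\pi$ and define
\begin{equation}\label{chi}
\begin{gathered}
\chi=\Phi-\tfrac12|\xi|^2,\qquad \Delta\Phi=0\ \text{ outside }D,\\
\p_n\chi=0\ \text{ on }\p D,\qquad \Phi=m\log|\xi|+O(|\xi|^{-1}).
\end{gathered}
\end{equation}
The field $\nabla\chi$ is the cross flow of slender body theory. Define $\chi_\tau,\Phi_\tau,m_\tau$ in the same way for $D_\tau$, with $-\frac12|\xi|^2$ replaced by $\tau^{-2}(\cos\theta-1)$ and with $m_\tau$ determined by the flux. Then $m_\tau\to m$, and $\chi_\tau\to\chi$ smoothly on bounded sets. Set $v^0=M\tau^2d\chi_\tau$.

\medskip
\noindent{\bf Problem I.} Find a $C^2$ shock $\Gamma=\{\theta=\theta_s(\varphi)\}$ and a bounded solution $(v,f,S)\in C^1(\Omega\cup\Gamma)$ of \eqref{con} with $q<c$, where $\Omega$ is the open region between the body and $\Gamma$, subject to the following conditions. On $\Gamma$, with $\nu$ the unit normal pointing upstream and $M_n=-v_\infty\cdot\nu$,
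\begin{equation}\label{rh}
M_n>1,\quad f=F_\infty,\quad v=v_\infty+\frac2{\gamma+1}\Big(M_n-\frac1{M_n}\Big)\nu,\quad S=\mathcal S(M_n).
\end{equation}
The normal component of $v$ tends to zero at the body, and no streamline reaches the body in finite time.
\medskip

The conditions \eqref{rh} are the entropy condition and the Rankine--Hugoniot relations. The function $\mathcal S$ is the entropy jump of a normal shock. It is smooth and strictly increasing, and $\mathcal S(M_n)=O((M_n-1)^3)$; see \cite{cf48}. We write $S_0(\eta)$ for the entropy at the point of $\Gamma$ with azimuth $\eta$, and label the streamline starting there by $\eta$.

For the existence theorem we make the following assumption.
\begin{enumerate}
\item[(H)] The domains $D_\tau$ and $D$ are strictly star-shaped about the origin and symmetric in the lines $\varphi=0$ and $\varphi=\pi/N$, for some integer $N\ge1$. In the sector $0\le\varphi\le\pi/N$, the field $\nabla\chi$ vanishes only at the points $P_0,P_1\in\p D$ with azimuths $\eta_0=0$ and $\eta_1=\pi/N$. The second derivative of $\chi|_{\p D}$ with respect to arclength equals $b>0$ at $P_0$ and $-a<0$ at $P_1$.
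\end{enumerate}
The corresponding points of $\p D_\tau$ are also denoted by $P_0,P_1$. Since $\Delta\chi=-2$, the Hessian of $\chi$ has the eigenvalues $b,-(2+b)$ at $P_0$ and $-a,-(2-a)$ at $P_1$.

\begin{theorem}\label{exist}
Let $M>1$ and $\gamma>1$. Assume {\rm(H)} with $a<1/2$. Then, for all small $\tau$, Problem I has a solution with the symmetries of the cone and the following properties.
\begin{enumerate}[(1)]
\item For some $\alpha\in(0,1)$ we have $\theta_s\in C^{2,\alpha}$ and $(v,f,S)\in C^{1,\alpha}_{\rm loc}(\Omega\cup\Gamma)$. With $C$ independent of $\tau$,
\begin{gather}
|v-v^0|\le C\tau^{1/4}|v^0|\quad\text{in }\Omega,\label{close}\\
\Big|\theta_s-\theta_\mu-\frac{3(\gamma+1)^2M^6}{8\beta^3}m_\tau^2\tau^4\Big|\le C\tau^{17/4}.\label{light}
\end{gather}
\item The pressure is H\"older continuous on $\overline\Omega$. On the body,
\begin{equation}\label{press}
p=\frac1\gamma+M^2\tau^2\Big(m_\tau\log\frac2{\beta\tau}-m-\chi-\frac12|\nabla\chi|^2\Big)+o(\tau^2).
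\end{equation}
\item The function $S_0$ is not constant. Every streamline with $0<\eta\le\pi/N$ converges to $P_1$, tangentially to the body if $\eta<\pi/N$. Away from $P_1$ and its mirror images, $S$ extends continuously to the body with the value $S_0(0)$. In every neighborhood of $P_1$ it takes all the values of $S_0$.
\end{enumerate}
\end{theorem}

The second theorem needs no symmetry.

\begin{theorem}\label{non}
Let $M>1$ and $\gamma>1$. Suppose that a trajectory of $\nabla\chi$ in $\mathbb R^2\setminus\overline D$ comes from infinity and converges to a point $P_*$, on the body or off it. Given $a_*>1/2$ and $C_*,r_*>0$, there is $\delta_0>0$ with the following property. For all small $\tau$, no solution of Problem I satisfies both
\begin{equation}\label{n1}
|\theta_s-\theta_\mu|\le\delta_0,\qquad |v-v^0|\le\delta_0(\tau+\theta)\quad\text{in }\Omega,
\end{equation}
and, for some $P$ with $|P-P_*|\le\delta_0$,
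\begin{equation}\label{n2}
V\cdot(\xi-P)\le-a_*|\xi-P|^2,\quad |V|\le C_*|\xi-P|\quad\text{in }\Omega\cap\{|\xi-P|<r_*\}.
\end{equation}
In particular, if {\rm(H)} holds with $1/2<a<3/2$, then for small $\delta_0$ and $\tau$ there is no solution with
\begin{equation}\label{n3}
|\theta_s-\theta_\mu|\le\delta_0,\qquad |v-v^0|\le\delta_0|v^0|\quad\text{in }\Omega.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Let $M>1$, $\gamma>1$, and let $\delta_0$ and $\tau$ be small.
\begin{enumerate}[(1)]
\item For the elliptic cone $x_1^2/A_1^2+x_2^2/A_2^2<\tau^2x_3^2$, $x_3>0$, the conclusions of Theorem \ref{exist} hold if $1<A_1/A_2<\sqrt2$. No solution satisfies \eqref{n3} if $A_1/A_2>\sqrt2$.
\item For the circular cone of half-angle $\tau$ at the angle of attack $\varkappa\tau$, the conclusions of Theorem \ref{exist} hold if $0<\varkappa<1/4$. No solution satisfies \eqref{n3} if $1/4<\varkappa<3/4$. If $\varkappa>\sqrt2$, then $\nabla\chi$ satisfies \eqref{n2} with some $a_*>1/2$ at a node off the body, and Theorem \ref{non} applies to this node.
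\end{enumerate}
\end{corollary}

\begin{proof}
The two potentials are classical. For the ellipse, regard $\xi$ as a complex number and put $A^2=A_1^2-A_2^2$. Then $\Phi=A_1A_2\log|\xi+\sqrt{\xi^2-A^2}|$ up to a constant. A zero of $\nabla\chi$ satisfies $|\xi|^4-A^2\bar\xi^{\,2}=A_1^2A_2^2$. Hence $\xi^2$ is real, and $\xi$ is one of the four vertices. Since $\Phi$ is constant on $\p D$, (H) holds with $N=2$, $b=A_1^2/A_2^2-1$ and $a=1-A_2^2/A_1^2$.

For the circular cone, $D$ is the unit disc centered at $(\varkappa,0)$. In polar coordinates $(\varrho,\phi)$ about this center,
\[
\chi=\log\varrho-\tfrac12\varrho^2-\varkappa(\varrho+\varrho^{-1})\cos\phi+\text{const}.
\]
For $\varkappa<1$, (H) holds with $N=1$ and $a=b=2\varkappa$. For $\varkappa>1$, the ray $\phi=\pi$, $\varrho>\varkappa$ ends at a node with the eigenvalues $-(1\pm\varkappa^{-2})$.
\end{proof}

\begin{remark}
{\it Theorem \ref{non} does not say that Problem I has no solution above the threshold. It says that a solution close to the slender body flow must have a different structure near the sink. We do not determine that structure. We also do not treat uniqueness, the case $a=1/2$, or the range $3/4\le\varkappa\le\sqrt2$.}
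\end{remark}

\subsection{The transport of the vorticity along the streamlines}

On the streamlines which start at $\Gamma$ we use the coordinates $(t,\eta)$, where $\p_t=v\cdot\nabla$ and $t=0$ on $\Gamma$. The following is the conical form of the Clebsch representation.

\begin{lemma}\label{cleb}
Let $v,f,S$ be $C^1$, with $S=S_0(\eta)$ and $h=B-\frac12(f^2+q^2)$, and suppose that $v-df$ has no tangential component on $\Gamma$. Define $\lambda$ by $\p_t\lambda+f\lambda=h$ and $\lambda|_\Gamma=0$. Then the second and third equations of \eqref{con} hold if and only if
\begin{equation}\label{cl}
v=df+\lambda\,dS.
\end{equation}
In this case $\mu=B-\frac12f^2-f\lambda$ satisfies
\begin{equation}\label{mu}
dv=S_0'(\eta)\big(\mu-\tfrac12q^2\big)\,dt\wedge d\eta,\qquad \p_t\mu+f\mu=-q^2\big(\lambda+\tfrac12f\big).
\end{equation}
\end{lemma}

\begin{proof}
The second equation says that $v-df=g\,d\eta$ for some $g$, and $g=0$ on $\Gamma$. We have $\nabla_vv=i_vdv+\frac12dq^2$ and $dp/\rho=dh-h\,dS$. So the third equation reads $i_vdv+f(v-df)=h\,dS$, that is, $\p_tg+fg=hS_0'$. This means $g=\lambda S_0'$. Differentiation gives \eqref{mu}.
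\end{proof}

\begin{lemma}\label{const}
Suppose that a solution of Problem I has $S_0$ constant on an interval. Then, in the band formed by the corresponding streamlines, either $\mathbf u$ is constant, or $f=f(\theta)$ and $v=df$.
\end{lemma}

\begin{proof}
On this arc of $\Gamma$, the quantity $\mathbf e_3\cdot\nu$ is constant. Where the geodesic curvature is nonzero, the tangent is therefore orthogonal to $\mathbf e_3$. As the curvature is continuous, the arc lies on a great circle or on a circle $\theta=\text{const}$. In the band, $v=df$ by \eqref{cl}, and the mass equation is the elliptic equation
\begin{equation}\label{pot}
(c^2I-v\otimes v):(\nabla^2f+fI)=0.
\end{equation}
By \eqref{rh}, the Cauchy data of $f$ are those of a uniform flow in the first case. In the second case they are invariant under rotations about $\mathbf e_3$. The claim follows from uniqueness in the Cauchy problem for second order elliptic equations with $C^1$ leading coefficients, and from the interior analyticity of $f$.
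\end{proof}

\section{The nonexistence of strongly attracting nodes}\label{s3}

\begin{proof}[Proof of Theorem \ref{non}]
Suppose that solutions with \eqref{n1} and \eqref{n2} exist along a sequence $\delta_0,\tau\to0$. Fix $a_1$ with $1/2<a_1<\min(a_*,1)$, and a large number $K$. Consider the compact arc of the given trajectory from $|\xi|=K$ to a point within $r_*/4$ of $P_*$. Since $V-\nabla\chi\to0$ uniformly near it, a narrow band of streamlines follows this arc with an error $o(1)$. By \eqref{n1} they come from an arc of $\Gamma$. By \eqref{n2} they converge to $P$.

\emph{Step 1. A lower bound for $\mu$.} Define $r$ on the band by $\p_t\log r=f$ and $r|_\Gamma=1$. In $|\xi|\ge K$ we have $|v-v_\infty|\le C\tau^2/\theta+2\delta_0\theta$ and $\p_t(f-F_\infty)=v\cdot(v-v_\infty)$. In the rest of the band $\int q^2dt\le C\tau^2$. Hence $f=F_\infty+o(1)$, and $0\le\lambda\le C$.

If $K$ is large, then $d\log\theta/d\log r\le-a_1$ in $|\xi|\ge K$. The compact arc takes a bounded time, and after it $d\log|\xi-P|/d\log r\le-a_1$. Thus $q\le Cr^{-a_1}$ on the band, uniformly along the sequence. By \eqref{mu}, $r\mu$ decreases to
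\[
J(\eta)=\mu|_\Gamma-\int_1^\infty q^2\big(\lambda+\tfrac12f\big)\frac{dr}f .
\]
Since $2a_1>1$, dominated convergence shows that $J$ tends uniformly to its value for the incoming flow started on the Mach cone. In that flow a particle starts at $x_3=\cos\theta_\mu$ and keeps its distance from the axis, with $f=Mx_3/r$ and $r\lambda=h(x_3-\cos\theta_\mu)/M$. This gives $J=h\cos\theta_\mu>0$. Therefore
\begin{equation}\label{lower}
\mu\ge c_0/r\quad\text{on the band, with }c_0>0.
\end{equation}

\emph{Step 2. The entropy is constant on the band.} Fix a solution far along the sequence; the constants may now depend on it. Suppose that $S_0'\ne0$ on a closed interval of labels. The corresponding streamlines cross each small circle $|\xi-P|=l$ once, and there $r\le Cl^{-1/a_1}$. Apply Stokes' theorem to the part of this subband between the circles of radii $l'<l$, and let $l'\to0$. By \eqref{n2}, the two arcs and the two streamlines contribute at most $Cl^2$ to the circulation. Also $\int q^2dt\le Cl^2$ inside the circle. So \eqref{mu} and \eqref{lower} give
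\[
l^{1/a_1}\le C\iint|S_0'|\,\mu\,dt\,d\eta\le Cl^2 .
\]
This fails as $l\to0$. Hence $S_0$ is constant on the band.

\emph{Step 3. Conclusion.} We apply Lemma \ref{const}. In its second case the streamlines are meridians, so $P$ is the pole. By \eqref{pot}, the function $g=f\sin\theta+f'\cos\theta$ satisfies $g'=-g\cot\theta/(1-q^2/c^2)$; this identity is also used in \cite{wy}. Since $g\to0$ as $\theta\to0$, we get $g=0$, and the flow is again uniform.

So $\mathbf u$ is constant in the band, points towards $P$, and has length $M+o(1)$. Along the compact arc this gives $V=-(\xi-P)+o(1)$, and hence $\nabla\Phi=P_*$ on that arc. This is impossible for large $K$, because $\nabla\Phi$ is nonzero near infinity and tends to zero.

Finally, if $1/2<a<3/2$, both eigenvalues of $\nabla^2\chi(P_1)$ are less than $-1/2$. Then \eqref{n3} implies \eqref{n2} at $P_1$, and \eqref{n1} with $C\delta_0$. The ray $\varphi=\pi/N$ provides the trajectory.
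\end{proof}

\section{The approximate solution and the linearized problem behind the weak shock}\label{s4}

From now on we assume (H) with $a<1/2$. Fix
\begin{equation}\label{alpha}
\alpha\in(0,1)\ \text{ with }\ 2\alpha(1-a)>1,\qquad p_0=\frac2{1-\alpha},\qquad\delta=\tau^{1/4}.
\end{equation}
Fix $K$ so large that $D\subset\{|\xi|<K/4\}$ and $|\nabla\Phi|$ is small for $|\xi|\ge K/2$. Put $I_j=\{|\xi|<jK\}\setminus\overline{D_\tau}$.

The notations $A\lesssim A'$ and $A=O(A')$ mean $|A|\le C|\log\tau|^CA'$. We write $A\asymp A'$ if the ratio lies between two positive constants. Unless stated otherwise, the constants do not depend on $\tau$ or on the regularization in Section \ref{s5}.

\subsection{The approximate solution}

Put $f=F_\infty-\psi$ and $v=df$ in \eqref{pot}. The linear part of the resulting equation is
\[
L_0\psi=\Delta\psi+2\psi-M^2\sin^2\theta\,(\psi_{\theta\theta}+\psi).
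\]
In the variable $\varsigma=\beta\tan\theta$ one has
\begin{equation}\label{L0}
L_0\big(\cos\theta\,w(\varsigma)\big)=\frac{\beta^2}{\cos\theta}\Big((1-\varsigma^2)w''+\frac{w'}\varsigma\Big).
\end{equation}
Set
\[
x=\theta_\mu-\theta,\qquad\kappa=\frac{\gamma+1}\beta,\qquad\eps=\frac{2(\gamma+1)^2M^6}{\beta^3}m_\tau^2\tau^4,\qquad x_s=-\frac{3\eps}{16}.
\]
We use three profiles:
\begin{gather*}
\psi_{\rm in}=M\tau^2\Big(m_\tau\log\frac2{\beta\tau}-m_\tau-\Phi_\tau\Big),\\
\psi_{\rm lin}=M\tau^2m_\tau\cos\theta\Big(\operatorname{arcosh}\frac1\varsigma-\sqrt{1-\varsigma^2}\Big),\\
\kappa\psi_{\rm sh}'(x)=\eps U,\quad x=\eps(U^2-U),\quad U\ge\tfrac34,\qquad\psi_{\rm sh}(x_s)=0.
\end{gather*}
The first is harmonic, and $L_0\psi_{\rm lin}=0$. The third satisfies
\begin{equation}\label{model}
(2x+\kappa\psi_{\rm sh}')\psi_{\rm sh}''=\psi_{\rm sh}',\qquad\kappa\psi_{\rm sh}'(x_s)+4x_s=0.
\end{equation}
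For $\theta\asymp\tau^{1/2}$ we have $\psi_{\rm in}-\psi_{\rm lin}=O(\tau^{5/2})$. For $x\asymp\tau^2$, both $\psi_{\rm lin}$ and $\psi_{\rm sh}$ equal $\frac23\kappa^{-1}\eps^{1/2}x^{3/2}(1+O(\tau))$. These estimates can be differentiated on the respective scales. We join the profiles by cutoff functions in $\tau^{1/2}\le\theta\le2\tau^{1/2}$ and in $\tau^2\le x\le2\tau^2$. The result $\psi_a$ is defined on the region $\Omega_0$ between the body and the circle $\Gamma_0=\{x=x_s\}$. Note that $d(F_\infty-\psi_a)=v^0$ for $\theta\le\tau^{1/2}$.

Put $X=x+\eps$. Around each point of $\overline\Omega_0$ take a box $Q$ whose sides in $\theta$ and $\varphi$ are small fixed multiples of $\theta X$ and $\sqrt X$. Let $|\cdot|_{j,Q}$ be the $C^{j,\alpha}$ norm on $Q\cap\overline\Omega_0$, after rescaling $Q$ to unit size. A $1$-form is measured by its components in the rescaled coordinates. Define
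\[
\|g\|_j=\sup_Q\frac{|g|_{j,Q}}{\tau^2X^{3/2}}\quad(j=1,2),\qquad\|g\|_0=\sup_Q\frac{\theta^2|g|_{0,Q}}{\tau^2X^{1/2}}.
\]
The norm $\|\cdot\|_1$ is also used on $\Gamma_0$. The superscript ``out'' means restriction to $|\xi|\ge2K$.

\subsection{The linearized problem}

Let $\omega_1$ vanish for $|\xi|\le4K$ and equal $1$ for $|\xi|\ge5K$. Let $\omega_2$ equal $1$ for $x\le\tau^2$ and vanish for $x\ge2\tau^2$. Define
\[
L=\Delta+\omega_1(L_0-\Delta)+\omega_2(\gamma+1)\p_x\big((\p_x\psi_a)\,\p_x\big),\qquad\mathcal B=\eps\p_x-8.
\]

\begin{proposition}\label{lin}
For small $\tau$, the problem $L\Psi=g$ in $\Omega_0$, $\mathcal B\Psi=g_s$ on $\Gamma_0$, $\p_n\Psi=0$ on the body, has a unique solution, and
\[
\|\Psi\|_2\le C\tau^{-1/20}\big(\|g\|_0+\|g_s\|_1\big).
\]
\end{proposition}

\begin{proof}
We construct a barrier $\mathfrak b$. Let $\sigma_0=1/100$. For $x\ge\tau^2$ take $\cos\theta\,w(\varsigma)$, where
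\[
w(1)=0,\qquad w'=-\frac{\sqrt{1-\varsigma^2}}\varsigma\Big(\frac\varsigma{1-\varsigma}\Big)^{\sigma_0}.
\]
The bracket in \eqref{L0} then equals $\sigma_0(1+\varsigma)w'/\varsigma<0$. For $x\le2\tau^2$ take
\[
\mathfrak b'(x)=C_0\eps^{1/2-\sigma_0}\frac{U^{2-2\sigma_0}}{2U-1},\qquad\mathfrak b(x_s)=\eps\mathfrak b'(x_s).
\]
Up to a relative error $O(\tau)$, $L\mathfrak b/\beta$ is there equal to
\[
(2x+\eps U)\mathfrak b''+(\eps U_x-1)\mathfrak b'=U\p_U\mathfrak b'-\frac{2U-2}{2U-1}\mathfrak b'=-2\sigma_0\mathfrak b'.
\]
Choose $C_0$ so that the two functions have the same leading term, a multiple of $x^{3/2-\sigma_0}$. For $x\asymp\tau^2$ they then agree, with their derivatives, up to a relative error $O(\tau)$, and we join them there. The difference $\Delta-L_0$ is negligible for $\theta\asymp\tau$. Thus
\[
\mathfrak b\asymp X^{3/2-\sigma_0},\qquad-L\mathfrak b\asymp X^{1/2-\sigma_0}\theta^{\sigma_0-2},\qquad\mathcal B\mathfrak b=-7\mathfrak b\ \text{ on }\Gamma_0.
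\]
Since $D$ is strictly star-shaped, $\mathfrak b$ increases along the normal pointing into the body. The maximum principle for $\Psi/\mathfrak b$ gives
\[
|\Psi|\le C\tau^{2-\sigma_0}(\|g\|_0+\|g_s\|_1)\,\mathfrak b\le C\tau^{-5\sigma_0}(\|g\|_0+\|g_s\|_1)\,\tau^2X^{3/2}.
\]
In every rescaled box, $\theta^2XL$ is uniformly elliptic with uniformly smooth coefficients, and the boundary conditions are uniformly oblique. The Schauder estimates and the Fredholm alternative \cite[Chapter 6]{gt} finish the proof.
\end{proof}

\subsection{The nonlinear remainder}

Let $\omega_s(x/\eps)$ equal $1$ for $x\le0$ and vanish for $x\ge\eps$. Given $\Psi$ with $\|\Psi\|_2^\out\le\delta$, define a diffeomorphism $\mathcal H:\Omega_0\to\Omega$ and a function $\psi$ by
\[
\mathcal H(x,\varphi)=\Big(x-\frac{\omega_s\Psi}{\psi_{\rm sh}'},\varphi\Big),\qquad\psi\circ\mathcal H=\psi_a+(1-\omega_s)\Psi.
\]
Then $\psi=0$ on $\Gamma=\mathcal H(\Gamma_0)$, and $\psi=\psi_a+\Psi$ to first order in $\Psi$. Functions and forms on $\Omega$ will be identified with their pullbacks to $\Omega_0$.

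Let $W$ be a $1$-form with no tangential component on $\Gamma_0$. Put
\begin{equation}\label{v}
F=F_\infty-\psi,\qquad v=dF+W,\qquad Z=v_\infty-v.
\end{equation}
On $\Gamma$ the field $Z$ is normal, so $M_n=v_\infty\cdot Z/|Z|$. Given also $f$, set $h=B-\frac12(f^2+q^2)$, $\hat\rho=((\gamma-1)h)^{1/(\gamma-1)}$ and
\begin{gather*}
\mathcal N=\hat\rho^{-1}\dv(\hat\rho v)+2f,\qquad\mathcal G=\eps\Big(|Z|-\frac2{\gamma+1}\big(M_n-M_n^{-1}\big)\Big),\\
\mathcal R=L\Psi+\mathcal N,\qquad\mathcal R_s=\mathcal B\Psi-\mathcal G.
\end{gather*}
When $v\cdot\nabla S=0$, the equation $\mathcal N=0$ is conservation of mass. The equation $\mathcal G=0$ is the condition on $v$ in \eqref{rh}.

\begin{lemma}\label{rem}
Let $\|\Psi\|_2^\out,\|W\|_1^\out\le\delta$. Suppose that in $|\xi|\ge2K$ we have $v\cdot\nabla f=q^2$, and that $e=f-F$ satisfies $|e|\lesssim\delta\tau^2X^{3/2}$ there. In this region, $\mathcal R$ and the tangential derivative of $\mathcal R_s$ are affine in $(\nabla^2\Psi,\nabla W)$. In the rescaled and normalized variables, the coefficients of $\nabla^2\Psi$ are $O(\delta)$. If moreover $\|e\|_1^\out\le\delta$, then
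\[
\|\mathcal R\|_0^\out+\|\mathcal R_s\|_1\lesssim\tau^{1/2}+\|W\|_1^\out+\|e\|_1^\out.
\]
\end{lemma}

\begin{proof}
Since $\nabla v_\infty+F_\infty I=0$, we have
\[
-c^2\mathcal N=(c^2I-v\otimes v):\big(\nabla Z+(\psi-e)I\big).
\]
Its linear part is $L_0\psi$ plus terms in $W$ and $e$. In a normalized box, all the nonlinear terms carry a factor $O(\tau^2X^{-1/2})$, which is $O(\tau)$ for $x\ge\tau^2$. In that region the matching estimates give $\|L_0\psi_a\|_0\lesssim\tau^{1/2}$, and the normalized coefficients of $L-L_0$ are $O(\tau)$. This proves the claims there.

For a box with $x\le2\tau^2$, freeze $X$ at its center. Write $x=X\hat x$, $\varphi=\sqrt X\hat\varphi$ and $Z=\tau^2X^{3/2}(Z_1d\hat x+Z_2d\hat\varphi)$. To leading order $c^2-v_\theta^2=2\beta x+(\gamma+1)Z_x$, where $Z_x$ is the $x$-component of $Z$. Hence
\[
-\frac{\mathcal N}{\tau^2\sqrt X}=\beta\Big[\Big(2\hat x+\frac{\kappa\tau^2}{\sqrt X}Z_1\Big)\p_{\hat x}Z_1-Z_1\Big]+M^2\p_{\hat\varphi}Z_2+O(X).
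\]
On $\Gamma$, we have $M_n-1=-\beta x-M^2Z_\varphi^2/(2Z_x^2)+O(\eps^2)$, and therefore
\[
\mathcal G=\eps\Big(Z_x+\frac{4x}\kappa+\frac{2M^2}{\gamma+1}\frac{Z_\varphi^2}{Z_x^2}\Big)+O(\eps^3).
\]
Note that $\eps^2\asymp\tau^2\eps^{3/2}$. The two error terms are $X$ and $\eps^3$ times uniformly smooth functions of the normalized unknowns. The substitution $\mathcal H$ is also uniformly smooth in these unknowns, and it keeps the equation affine in the highest derivatives.

By \eqref{model}, the leading terms vanish at $\psi_{\rm sh}$. Their linearizations in $\Psi$ are the leading part of $L$ and
\[
\eps\Big(\Psi_x-\frac{\kappa\psi_{\rm sh}''+4}{\kappa\psi_{\rm sh}'}\Psi\Big)\Big|_{x=x_s}=\mathcal B\Psi,
\]
because $\kappa\psi_{\rm sh}''(x_s)=2$ and $\kappa\psi_{\rm sh}'(x_s)=3\eps/4$. Taylor's formula and $\delta^2=\tau^{1/2}$ give the result.
\end{proof}

\section{The existence of rotational conical flows with Ferri's singularities}\label{s5}

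\subsection{The regularized problem}

We cut off the vorticity after a large time $k$ and let $k\to\infty$ at the end. Let $\mathcal X$ be the space of pairs $(\Psi,W)\in C^{2,\alpha}\times C^{1,\alpha}(\overline\Omega_0)$ which are invariant under the symmetries, satisfy $\p_n\Psi=W\cdot n=0$ on the body, and have $W$ normal on $\Gamma_0$. Let $\mathcal U\subset\mathcal X$ be the open neighborhood of $0$ defined by
\begin{equation}\label{boot}
\|\Psi\|_2^\out<\delta,\quad\|W\|_1^\out<\delta,\quad\sup_{I_3}\frac{|V-\nabla\chi_\tau|}{|\nabla\chi_\tau|}<\delta,\quad\|\Psi\|_2+\|W\|_1<C_k.
\end{equation}
Here $V$ is given by \eqref{v}, and $C_k$ will be chosen below. The third quantity is a continuous seminorm, since $V(P_j)=0$ by symmetry and tangency. No constant in the a priori estimates will depend on $C_k$.

Let $(\Psi,W)\in\overline{\mathcal U}$. The function $\chi_\tau$ increases along the streamlines. The point $P_1$ is a sink, and $P_0$ is a saddle whose unstable manifold lies on the body. So every point of $\Omega$ lies on a streamline from $\Gamma$, and $(t,\eta)$ are global coordinates.

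Let $\vartheta_1\in[0,1]$. Let $S_0$ be $\vartheta_1$ times the convolution of $\mathcal S(M_n)$ with an even mollifier of width $1/k$. The function $\tau^{-4}(M_n-1)$ is bounded in $C^{1,\alpha}$ with respect to $\varphi/\tau^2$. Since $S_0'(\eta_j)=0$ by symmetry,
\begin{equation}\label{S0}
|S_0'|\lesssim\tau^{10},\qquad[S_0']_\alpha\lesssim\tau^8,\qquad|S_0'(\eta)|\lesssim\tau^8|\eta-\eta_j|^\alpha\quad(j=0,1).
\end{equation}
Let $\omega=\omega(t-k)$ be a cutoff function equal to $1$ for $t\le k$ and to $0$ for $t\ge k+1$. We take $k$ so large that $\omega=1$ for $|\xi|\ge K/2$. Put $S=S_0(\eta)$ and solve
\begin{equation}\label{tr}
\begin{gathered}
\p_tf^*=q^2,\qquad\p_t\lambda=\omega\big(\mu-\tfrac12q^2\big),\qquad\mu=B-\tfrac12(f^*)^2-f^*\lambda,\\
f^*=F_\infty,\quad\lambda=0\quad\text{on }\Gamma.
\end{gathered}
\end{equation}
Let $f^*(P_j)$ be the limit of $f^*$ along the ray $\varphi=\eta_j$. Let $\bar f(\varphi)$ interpolate between these two numbers by a fixed smooth symmetric function which is constant near each $\eta_j$. Define
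\[
f=\omega f^*+(1-\omega)\bar f,\qquad T=\int_0^tf\,dt.
\]
Integrating $\p_t(f^*-F)=v\cdot W$ gives $|f-F|\lesssim\delta\tau^2X^{3/2}$ for $|\xi|\ge2K$, as required in Lemma \ref{rem}. In $I_4$ we have $\int q^2dt\lesssim\tau^2$, so $f^*$ and $f$ are $M+O(\tau^2)$ and $\hat\rho=1+O(\tau^2)$. The functions $\lambda$ and $\mu$ are bounded, and
\begin{equation}\label{mu2}
|\p_t\mu+\omega f^*\mu|\le Cq^2.
\end{equation}

Let $j_0(\eta)\,d\eta$ be the flux of $\hat\rho v$ into $\Omega$ through $\Gamma$, and let $dA$ be the area form oriented by $(t,\eta)$. Put
\begin{equation}\label{zeta}
\mathcal Z=S_0'(\eta)\,\p_t\lambda\,\frac{\hat\rho\,e^{2T}}{j_0(\eta)}\,dA.
\end{equation}
Let $\zeta$ be the density of its pullback to $\Omega_0$. Solve $\Delta\Upsilon=\zeta$ in $\Omega_0$, with $\Upsilon=0$ on the body and $\p_\theta\Upsilon=0$ on $\Gamma_0$, and put $W'=*d\Upsilon$. Then $dW'=\mathcal Z$. Let $\Psi'$ be given by Proposition \ref{lin} with the data $\mathcal R,\mathcal R_s$. This defines a map $\mathcal T_{\vartheta_1}:\overline{\mathcal U}\to\mathcal X$, $(\Psi,W)\mapsto(\Psi',W')$.

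The functions $f$, $\p_tf$ and $\zeta$ involve only the flow up to the time $k+1$ and the numbers $f^*(P_j)$. They are therefore bounded in $C^{1,\alpha}$ on $\overline{\mathcal U}$, and depend continuously and compactly on $(\vartheta_1,\Psi,W)$ with values in $C^\alpha$. In particular the map to $W'$ is compact. The coefficients of $\nabla^2\Psi$ in the remainders are $O(\delta)$ by Lemma \ref{rem}, and $O(\tau^2)$ in $I_4$. By the product rule in H\"older spaces and Proposition \ref{lin}, two inputs satisfy
\[
\|\Psi_1'-\Psi_2'\|_2\le O(\tau^{-1/20}\delta)\|\Psi_1-\Psi_2\|_2+C(\tau)\|W_1-W_2\|_1+(\text{compact terms}).
\]
The last terms are $C^\alpha$ distances between lower order coefficients and the $C^2\times C^1$ distance between the inputs. Give $\|W\|_1$ a large weight in the norm of $\mathcal X$. Then $\mathcal T$ reduces the Kuratowski measure of noncompactness by a factor less than $1$.

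We deform $\mathcal T_1$ to $0$ through the maps $\vartheta_2\mathcal T_{\vartheta_1}$, where $(\vartheta_1,\vartheta_2)$ runs along the segments from $(1,1)$ to $(0,1)$ and then to $(0,0)$. The degree of strict set contractions is invariant under such a homotopy if there is no fixed point on $\p\mathcal U$ \cite[Section 9]{de85}. So the next proposition implies that $\mathcal T_1$ has a fixed point in $\mathcal U$.

\begin{proposition}\label{apr}
For small $\tau$, all large $k$ and a suitable $C_k$, every fixed point in $\overline{\mathcal U}$ of this homotopy satisfies the strict inequalities \eqref{boot}.
\end{proposition}

The proof occupies the next three subsections. At a fixed point with $\vartheta_2=1$ we have $\mathcal N=0$, which gives the flux identity
\begin{equation}\label{area}
\hat\rho\,dA=j_0(\eta)e^{-2T}dt\wedge d\eta.
\end{equation}
Hence $dv=\mathcal Z=d\lambda\wedge dS$. The form $v-df^*-\lambda\,dS$ is thus closed, annihilates $\p_t$, and vanishes along $\Gamma$. It follows that
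\begin{equation}\label{cl2}
v=df^*+\lambda\,dS.
\end{equation}
At a fixed point with $\vartheta_2<1$ we have $S=0$, $W=0$ and $f^*=F$, so \eqref{cl2} still holds. The remainders are multiplied by $\vartheta_2$. In $I_4$ the mass equation holds with $\hat\rho$ and $f$ replaced by $\hat\rho^{\vartheta_2}$ and $\vartheta_2f+(1-\vartheta_2)F_\infty$. With these replacements all the estimates below apply, since \eqref{area} is then needed only in $I_4$. We write them for $\vartheta_2=1$.

\subsection{The estimates away from the body}\label{away}

\emph{Step 1. Transport in the outer region.} In $|\xi|\ge2K$ use the coordinates $(\log\theta,\varphi)$. By \eqref{boot}, the local Lipschitz constant of $v$ is at most $C(\theta^2+\tau^2/\theta^2)$, and $-\p_t\log\theta\asymp1$. So this constant has a bounded integral along every streamline. Hence $\eta,T,f,\lambda$ and $j_0$ have Lipschitz constants $O(1)$, and $e^T\asymp1/\theta$. The Jacobian of $\mathcal H$ has a $C^\alpha$ norm $O(\tau^{-4})$. By \eqref{S0} and \eqref{zeta}, on balls of radius comparable to $\theta$,
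\begin{equation}\label{z1}
|\zeta|\lesssim\tau^{10}\theta^{-2},\qquad\theta^\alpha[\zeta]_\alpha\lesssim\tau^6\theta^{-2}.
\end{equation}

\emph{Step 2. Regularity in the inner region.} In $I_4$, let $s$ be the increase of $T$ since the streamline entered $I_4$. Let $\ell$ be the distance in $\xi$ to the set of stagnation points. Then $|V|\asymp\ell$ and $d\xi/ds=(1+O(\tau^2))V$. By \eqref{area}, every arc transversal to the streamlines satisfies
\begin{equation}\label{flux}
\int|V\cdot n|\,|d\xi|\asymp\int e^{-2s}|d\eta|.
\end{equation}

We shall use the following argument three times. The mass equation gives $\dv V$ as a bounded function plus $O(\tau^2)\nabla V$. So, where $\curl V$ is bounded, the local $W^{1,p_0}$ estimate for the div--curl system bounds $V$ in $C^\alpha$. Where $s$ is bounded, $\ell$ is bounded below, $\curl V$ is bounded by \eqref{zeta}, and $|\nabla\eta|\asymp1$ by \eqref{flux}. There $(\eta,\chi_\tau)$ are locally bi-Lipschitz coordinates. We integrate \eqref{tr} using $dt=\Lambda\,d\chi_\tau/(MV\cdot\nabla\chi_\tau)$. The $C^\alpha$ bound for $V$ upstream then gives $C^\alpha$ bounds for $t,f^*,\lambda,T$, and hence for $f$, $\p_tf$ and $\curl V$. The Schauder estimates now bound $V$ in $C^{1,\alpha}$.

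First apply this in $|\xi|\ge K/2$, where $s\le C$. We obtain $\|V\|_{C^{1,\alpha}(I_4\setminus I_1)}\lesssim1$, and \eqref{z1} extends to $|\xi|\ge K$.

Next fix $\tau$ and $k$. On $\{t\le k+2\}$ the function $s$ is bounded, and on $\{t\ge k+1\}$ we have $\curl V=0$ and $f=\bar f$. So $\zeta$ is bounded in $C^\alpha$, and $V$ in $C^{1,\alpha}$, up to the body. This bounds $\|\Psi\|_2+\|W\|_1$ in terms of $\tau$ and $k$ only. We choose $C_k$ larger than this bound.

\emph{Step 3. The estimate for $W$.} By \eqref{mu2}, $\int|\p_t\lambda|\,dt\le C$ on each streamline. So $\|\zeta\|_{L^1}=\iint|S_0'\p_t\lambda|\,dt\,d\eta\lesssim\tau^{10}$. The Green function of the problem for $\Upsilon$ is at most $C(|\log\tau|+|\log\operatorname{dist}|)$, as one sees by conformal reflection in $\Gamma_0$ and comparison with a disc. Together with \eqref{z1}, this gives $|\Upsilon|\lesssim\tau^{10}$ for $|\xi|\ge3K/2$. Local elliptic estimates then yield, for $|\xi|\ge2K$,
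\[
\theta|W|\lesssim\tau^{10},\qquad\theta^2|\nabla W|+\theta^{2+\alpha}[\nabla W]_\alpha\lesssim\tau^6.
\]
Since $X\ge13\eps/16$, we get $\|W\|_1^\out\lesssim\tau^2$. The function $e=f-F$ vanishes on $\Gamma$, and $de=W-\lambda\,dS$ by \eqref{cl2}. Here $\theta|dS|\lesssim\tau^{10}$. The H\"older seminorm of $dS$ on a rescaled box is $O(\tau^8/\theta)$ by \eqref{S0} and \eqref{area}. Hence $\|e\|_1^\out\lesssim\tau^2$ as well.

\emph{Step 4. The estimate for $\Psi$.} Lemma \ref{rem} now gives $\|\mathcal R\|_0^\out+\|\mathcal R_s\|_1\lesssim\tau^{1/2}$. In $I_4$ we have $\dv W=0$, and therefore
\[
\Delta\Psi=\mathcal R=2(f-F_\infty)+v\cdot\nabla\log\hat\rho=2(\hat\rho f-F_\infty)+\dv\big((\hat\rho-1)v\big).
\]
By the first expression and Step 2, the norm $\|\mathcal R\|_0$ on $I_4\setminus I_1$ is $O(\tau^2)$.

Let $\omega_3$ equal $1$ on $I_2$ and vanish outside $I_3$. Solve $\Delta\Psi_1=\omega_3\mathcal R$ in $I_4$, with zero Neumann data on the body and zero Dirichlet data on $|\xi|=4K$. By the second expression, $\Delta_\xi\Psi_1$ is a function of size $O(\tau^4)$ plus the divergence of a tangent field of size $O(\tau^4)$. So $|\Psi_1|\lesssim\tau^4$, and the same bound holds in $C^{2,\alpha}(I_4\setminus I_2)$. Cut off $\Psi_1$ in $I_4\setminus I_3$, subtract it from $\Psi$, and apply Proposition \ref{lin}. We conclude that
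\begin{equation}\label{outer}
\|\Psi\|_2^\out+\|W\|_1^\out\lesssim\tau^{9/20}.
\end{equation}
This improves the first two inequalities in \eqref{boot}.

\subsection{The streamlines near the stagnation points}

We work in the sector $0\le\varphi\le\pi/N$ and in the variable $\xi$. Let $y$ be the distance to the body. Let $z$ be the arclength along the body, measured from $P_j$ when we are near $P_j$. Near $P_j$,
\[
V=\big((n-2)z,\,-ny\big)+o(\ell)\quad\text{as }\ell+\tau\to0,
\]
where $n=2+b$ at $P_0$ and $n=2-a$ at $P_1$. The assumption $a<1/2$ says that $n>3/2$ at both points. By \eqref{alpha} we can fix $\sigma$ such that, for both values of $n$,
\begin{equation}\label{sig}
0<2\sigma<\alpha\Big(2-\frac2n\Big)-\frac1n,\qquad\sigma\le\frac1{2p_0}.
\end{equation}

Let $\mathcal W=\{0\le y\le2\kappa_0\,\bar y(z)\}$, where $\bar y$ is smooth, positive between $P_0$ and $P_1$, and equal to $z$ near each of them. Fix $\kappa_0$ so small that, in $\mathcal W$, the component of $V$ along the body has size comparable to $\ell$. Let $\varpi$ be a cutoff function supported in $\mathcal W$, equal to $1$ for $y\le\kappa_0\bar y(z)$, with $|\nabla\varpi|\le C/\ell$.

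Put $\hat\mu=\Lambda\mu/(M\tau)^2$. Let $\p_\parallel$ and $\p_\perp$ be the derivatives along $V/|V|$ and along its left normal. The equation $dv=d\lambda\wedge dS$ becomes
\begin{equation}\label{crocco}
|V|\curl V=\omega\big(\hat\mu-\tfrac12|V|^2\big)\p_\perp S.
\end{equation}
In $\mathcal W$ define
\[
\mathcal I(z,y)=\int_y^{2\kappa_0\bar y(z)}\Big(1+\frac{|\hat\mu|}{\ell^2}\Big)\mathbf 1_{\{t\le k+1\}}\,|\p_yS|\,dy',
\]
and put $\mathcal I=0$ outside $\mathcal W$.

\begin{lemma}\label{key}
Let $G=\ell^\sigma+\mathbf 1_{\mathcal C}$, where $\mathcal C=\{y\le Cz^{3/2}\}$ is a cusp at $P_1$ with $C$ large. Then, in $I_3$,
\[
\mathcal I+(1-\varpi)|\curl V|\lesssim\tau^6G,\qquad|f-\bar f|+|\p_tf|\lesssim\tau^2G.
\]
\end{lemma}

\begin{proof}
Fix $\iota>0$, small compared with $2n-3$ and with the gap in \eqref{sig}. For small $y_0$ consider the two triangles at $P_j$
\[
A_j=\{\kappa_0z\le y\le y_0\},\qquad A_j'=\{0\le y\le\kappa_0z\le y_0\}.
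\]
If $y_0$ and $\tau$ are small, the streamlines cross the common side only from $A_j$ to $A_j'$, and
\begin{equation}\label{rates}
\Big|\frac{d\log y}{ds}+n\Big|\le\iota\ \text{ in }A_j,\qquad\Big|\frac{d\log z}{ds}-(n-2)\Big|\le\iota\ \text{ in }A_j'.
\end{equation}

From points at a fixed positive distance from the body, the backward trajectories of $\nabla\chi$ leave $I_4$ in bounded time. The same is true for $V$ when $\tau$ is small, so $s\le C$ at such points. Moreover $|\hat\mu|\le C\tau^{-2}$ everywhere, and $\eta$ is monotone on the segments $z=\text{const}$ in $\mathcal W$. With \eqref{S0} and \eqref{zeta}, this proves the lemma outside any fixed neighborhood of the points $P_j$. It also gives $s\le C$ on the top side of $A_j$.

\emph{The triangle $A_j$.} By \eqref{rates}, $C^{-1}y^{1/n+C\iota}\le e^{-s}\le Cy^{1/n-C\iota}$. The flux through the segment of $A_j$ at height $y$ is at most $Cy^2$. So \eqref{flux} gives
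\begin{equation}\label{label}
|\eta-\eta_j|\le Cy^{2-2/n-C\iota}\quad\text{in }A_j.
\end{equation}
By \eqref{mu2}, for $t\le k$,
\begin{equation}\label{mu3}
\frac{d|\hat\mu|}{ds}\le-(1-\iota)|\hat\mu|+C\ell^2.
\end{equation}
The interval $k\le t\le k+1$ changes the resulting bounds only by a constant factor, and $\hat\mu$ is not used afterwards. In $A_j$ the source $\ell^2$ decays faster than $e^{-s}$. Therefore $|\hat\mu|\lesssim\tau^{-2}y^{1/n-C\iota}$ there. By \eqref{zeta}, \eqref{S0}, \eqref{label} and \eqref{sig},
\[
|\curl V|\lesssim|S_0'|\,e^{2s}(|\hat\mu|+\ell^2)\lesssim\tau^6y^{\alpha(2-2/n)-1/n-C\iota}\lesssim\tau^6\ell^{2\sigma}\quad\text{in }A_j.
\]

\emph{The integral $\mathcal I$.} For a point of $A_j'$, let $y_*$ be the height at which its streamline left $A_j$. Put $y_*=y_0$ if the streamline never met $A_j$, and put $y_*=y$ for points of $A_j$. In $A_j'$, \eqref{rates} and \eqref{mu3} give
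\[
\frac d{ds}\frac{|\hat\mu|}{z^2}\le-(2n-3-3\iota)\frac{|\hat\mu|}{z^2}+C.
\]
Since $n>3/2$, it follows that in both triangles
\begin{equation}\label{ystar}
1+\frac{|\hat\mu|}{\ell^2}\lesssim\tau^{-2}y_*^{1/n-2-C\iota},\qquad|\eta-\eta_j|\le Cy_*^{2-2/n-C\iota}.
\end{equation}
By \eqref{S0}, the streamlines with $y_*\asymp2^{-i}$ contribute to $\mathcal I$ at most $O(\tau^6)$ times $2^{-i}$ raised to the power
\[
(1+\alpha)\Big(2-\frac2n\Big)+\frac1n-2-C\iota=\alpha\Big(2-\frac2n\Big)-\frac1n-C\iota>2\sigma.
\]
Summing over $i$, we get
\begin{equation}\label{I}
\mathcal I\lesssim\tau^6(\sup y_*)^{2\sigma},
\end{equation}
where the supremum is taken over the segment of integration.

At $P_0$, every streamline in $A_0'$ comes from $A_0$, and $z$ increases along it. So $y_*\le C\ell$.

At $P_1$, let $(z,y)\in A_1'$ and $z_1=y_*/\kappa_0$. The streamlines below this point have crossed the segment of $A_1'$ at $z_1$, where their total flux was at most $Cz_1^2$. By \eqref{rates} and $a<1/2$, $s$ has increased since then by at least $\frac32\log(z_1/z)$. Hence \eqref{flux} gives $yz\le Cz_1^2(z/z_1)^3$, that is,
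\begin{equation}\label{thin}
y\le Cz^2/y_*.
\end{equation}
Outside the cusp $\mathcal C$ we thus have $y_*\le C\ell^{1/2}$. With \eqref{I}, this proves $\mathcal I\lesssim\tau^6G$.

\emph{The radial velocity.} The same bounds for $y_*$, with \eqref{ystar}, give $|\eta-\eta_j|\le CG$. Join $P_j$ to $(z,y)$ along the line of symmetry up to the height $\max(y,\kappa_0z)$, then with $y$ constant, and then with $z$ constant. The label $\eta$ is monotone on each piece. Integrating \eqref{cl2} along this path gives $|f^*-f^*(P_j)|\lesssim\tau^2G$. The last claim follows from
\[
f-\bar f=\omega(f^*-\bar f),\qquad\p_tf=\omega q^2+\omega'(f^*-\bar f)+(1-\omega)\p_t\bar f.\qedhere
\]
\end{proof}

\subsection{The estimate of the cross flow up to the body}

Lemma \ref{key} gives no pointwise control of the vorticity where $\varpi=1$. We remove this vorticity by changing the length of $V$.

For a $C^1$ function $g$ supported in $\mathcal W\cap\{t\le k+1\}$, put
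\[
\mathcal Kg=-\int_y^{2\kappa_0\bar y(z)}g\,\p_yS\,dy'.
\]
Then $\p_y\mathcal Kg=gS_y$. An integration by parts gives
\[
\p_z\mathcal Kg=gS_z-\int_y^{2\kappa_0\bar y(z)}(g_zS_y-g_yS_z)\,dy'.
\]
Since $S$ is constant on the streamlines, the last integrand is $S_y$ times the derivative of $g$ with respect to $z$ along a streamline. Therefore
\begin{equation}\label{K}
|\nabla\mathcal Kg-g\nabla S|\le\frac C\ell\int_y^{2\kappa_0\bar y(z)}\Big|\frac{dg}{ds}\Big||S_y|\,dy'.
\end{equation}
No derivative of $g$ across the streamlines appears here. Define
\[
H=\mathcal K(\varpi\omega),\qquad E=\mathcal K(e^{-H}\varpi\omega\hat\mu),\qquad\widetilde V=\Big(e^{-H}+\frac{2E}{|V|^2}\Big)^{1/2}V.
\]
The factor $e^{-H}$ is a localized form of the substitution of Munk and Prim \cite{mp47}. The term $E$ accounts for the variation of the total pressure of the cross flow. We have $|d(\varpi\omega)/ds|\le C$ and $|d\hat\mu/ds|\le C(|\hat\mu|+\ell^2)$. Applying \eqref{K} first to $H$ and then to $E$, we obtain
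\begin{equation}\label{HE}
\begin{aligned}
|H|&\lesssim\mathcal I,&\nabla H&=\varpi\omega\nabla S+O(\mathcal I/\ell),\\
|E|&\lesssim\mathcal I\ell^2,\qquad&\nabla E&=e^{-H}\varpi\omega\hat\mu\nabla S+O(\mathcal I\ell).
\end{aligned}
\end{equation}
In particular $\widetilde V=(1+O(\mathcal I))V$. For fixed $k$, the functions $H$ and $E$ vanish near the points $P_j$, and $\widetilde V\in C^{1,\alpha}(\overline{I_3})$.

Let $\Theta$ be the angle of $V$. For any field with length $Q$ and angle $\Theta$, the divergence is $\p_\parallel Q+Q\p_\perp\Theta$ and the curl is $Q\p_\parallel\Theta-\p_\perp Q$. By \eqref{crocco} and \eqref{HE},
\begin{align*}
\tfrac12\p_\parallel|\widetilde V|^2&=\tfrac12e^{-H}\p_\parallel|V|^2+O(\mathcal I\ell),\\
\tfrac12\p_\perp|\widetilde V|^2&=e^{-H}\Big(\tfrac12\p_\perp|V|^2+\varpi\omega\big(\hat\mu-\tfrac12|V|^2\big)\p_\perp S\Big)+O(\mathcal I\ell)\\
&=e^{-H}\Big(|V|^2\p_\parallel\Theta-(1-\varpi)|V|\curl V\Big)+O(\mathcal I\ell).
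\end{align*}
Since $|\widetilde V||\nabla\Theta|\le|\nabla\widetilde V|$, these identities imply
\begin{equation}\label{dc}
\begin{gathered}
\big|\p_\parallel|V|\big|+|V||\nabla\Theta|\lesssim1+|\nabla\widetilde V|,\\
|\dv\widetilde V-\dv V|+|\curl\widetilde V|\lesssim\mathcal I(1+|\nabla\widetilde V|)+(1-\varpi)|\curl V|.
\end{gathered}
\end{equation}

The mass equation reads $\dv V=-2\Lambda f/M-V\cdot\nabla\log\hat\rho$, while $\Delta\chi_\tau=-2\Lambda\cos\theta$. By Lemma \ref{key} and \eqref{dc},
\[
|V\cdot\nabla\log\hat\rho|\lesssim\tau^2G(1+|\nabla\widetilde V|).
\]
The function $g_0=2\Lambda(\cos\theta-\bar f/M)$ is $O(\tau^2)$ in $C^1$. So $Y=\widetilde V-\nabla\chi_\tau$ is tangent to the body and satisfies
\begin{equation}\label{Y}
|\dv Y-g_0|+|\curl Y|\lesssim\tau^2G(1+|\nabla Y|)\quad\text{in }I_3.
\end{equation}

For a function $g$ on $I_3$ define
\[
\|g\|_*=\|g\|_{L^{p_0}}+\sum_{j=0,1}\inf_{c_j}\Big(|c_j|+\sup_{0<l<1}l^{-\sigma-2/p_0}\|g-c_j\|_{L^{p_0}(I_3\cap B_l(P_j))}\Big),
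\]
where the $c_j$ are constants. A symmetric field $Y$ tangent to the body satisfies
\begin{equation}\label{cz}
\|\nabla Y\|_*\le C\big(\|\dv Y\|_*+\|\curl Y\|_*+\|Y\|_{C^{1,\alpha}(I_3\setminus I_2)}\big).
\end{equation}
The $L^{p_0}$ part is the usual div--curl estimate. For the rest, straighten the body conformally near $P_j$, subtract a linear tangent field which accounts for the constants, and reflect. It then remains to use the pointwise estimate of Calder\'on and Zygmund \cite{cz61}: if the $L^{p_0}$ means of $\Delta u$ over $B_l$ are at most $l^\sigma$, with $0<\sigma<1$, and $\|u\|_{L^{p_0}(B_1)}\le1$, then there is a matrix $A$ with $|A|\le C$ such that the means of $\nabla^2u-A$ are at most $Cl^\sigma$ for $l\le1/2$.

The cusp $\mathcal C$ occupies a fraction at most $Cl^{1/2}$ of $B_l(P_1)$. By \eqref{sig}, the $L^{p_0}$ mean of $G$ over $B_l(P_j)$ is thus at most $Cl^\sigma$. Also $G$ is bounded, and $G|\nabla Y|\le G|c_j|+C|\nabla Y-c_j|$. So \eqref{Y}, \eqref{cz} and \eqref{outer} give
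\[
\|\nabla Y\|_*\lesssim\tau^2\big(1+\|\nabla Y\|_*\big)+\tau^{9/20}.
\]
The left side is finite, because $Y\in C^{1,\alpha}$ and $\sigma<\alpha$. Hence
\begin{equation}\label{final}
\|\nabla Y\|_*\lesssim\tau^{9/20}.
\end{equation}
Since $Y(P_j)=0$, Morrey's inequality on the balls $B_l(P_j)$ gives $|Y|\lesssim\tau^{9/20}\ell$. Finally $|V-\widetilde V|\lesssim\tau^6\ell$. This improves the third inequality in \eqref{boot}, and Proposition \ref{apr} is proved.\qed

\subsection{The passage to the limit}

\begin{proof}[Proof of Theorem \ref{exist}]
Fix a small $\tau$, and take a fixed point of $\mathcal T_1$ for each large $k$.

We first show that the backward streamline from a point at distance at least $d_0$ from the body stays at a distance $d_1(d_0)>0$ from it, uniformly in $k$. It suffices to consider $I_3$ and streamlines off the lines of symmetry. Suppose that a streamline comes within $d_1<d_0/4$ of the body, and join it there to the body by a normal segment. The flux into the region enclosed by this segment, the body and the rest of the streamline is at most $Cd_1$. Suppose that a later point of the streamline is at distance $d_0$ from the body. Then an arc of a level curve of $\chi_\tau$, of length $d_0/2$ and starting at this point, lies in that region. Its flux is bounded below in terms of $d_0$. By \eqref{area} the flux decreases downstream, so $d_1$ is bounded below.

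Since $\chi_\tau$ increases at a definite rate away from the points $P_j$, the time $t$ is therefore bounded on compact sets away from the body, uniformly in $k$. On such sets $\omega=1$ and $f=f^*$ for large $k$. The argument of Step 2 in Section \ref{away} bounds $v$ there in $C^{1,\alpha}$, and the transport equations then bound $f,\lambda,S$ in $C^{1,\alpha}$. Along a subsequence, the shocks converge in $C^2$, and these functions converge locally in $C^1$ up to the shock.

The limit satisfies $\mathcal N=\mathcal G=0$, $S_0=\mathcal S(M_n)$, $\p_t\lambda+f\lambda=h$ and \eqref{cl}. By Lemma \ref{cleb}, it solves \eqref{con}. The bounds \eqref{boot} give $M_n-1\asymp\tau^4$ and $c^2-q^2\asymp X$. They also give \eqref{close}, and \eqref{light} follows from $x=x_s-\Psi/\psi_{\rm sh}'$ on $\Gamma$.

By \eqref{final}, we may assume that the fields $\widetilde V$ converge uniformly on $\overline{I_3}$. Their limit is continuous and tangent to the body, and $V$ is a bounded multiple of it. So the normal velocity tends to zero at the body. By \eqref{dc} and \eqref{final}, $\nabla_vv\in L^{p_0}(\Omega)$. The momentum equation then gives $p\in W^{1,p_0}(\Omega)$, so $p$ is H\"older continuous. Next, $f=F_\infty-\psi_a+O(\delta\tau^2)$ on $|\xi|=2K$. Along the streamlines in $I_2$,
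\[
|\p_t(f-F_\infty+\psi_a)|=|v\cdot(v-v^0)|\le C\delta q^2,
\]
so the same estimate holds in $I_2$. Bernoulli's law and $S=O(\tau^{12})$ now give \eqref{press}.

By \eqref{label}, a streamline with label $\eta>0$ stays away from $P_0$, uniformly in $k$. The same holds for all the labels in $[\eta/2,\eta]$. Outside a given neighborhood of $P_1$, the function $s$ is bounded on these streamlines. By \eqref{flux}, they keep the streamline $\eta$ at a positive distance from the body there. Hence no streamline of the limit reaches the body in finite time, and $\eta\to0$ as one approaches the body away from $P_1$. This gives the boundary value $S_0(0)$. As $\chi_\tau$ increases along it, every streamline with $\eta>0$ converges to $P_1$. If $\eta<\pi/N$, then \eqref{ystar} bounds $y_*$ from below, and \eqref{thin} shows that the streamline is tangent to the body.

It remains to see that $S_0$ is not constant. Otherwise the closed curve $\Gamma$ would be a circle $\theta=\text{const}$, by the proof of Lemma \ref{const}, and all the streamlines would be meridians. They could not then converge to the single point $P_1$, which is not the pole. This completes the proof.
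\end{proof}

\end{document}
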